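\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{thmno}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tK}{\widetilde{K}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\res}{res}

\title[Uniformization of commuting rational maps]
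{Uniformization of commuting rational maps without rank one factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f,g$ be commuting dominant rational self-maps of a complex variety $X$. Say that they
have a \textit{rank one factor} if they induce, on some quotient of $X$ of positive dimension,
two maps satisfying a non-trivial relation $f^ag^b=f^cg^d$. Ritt described in 1923 the pairs
without such a factor on the projective line. We extend his theorem to all dimensions, with no
assumption of regularity, positivity or primitivity. On a finite Galois cover of $X$, both maps
preserve a fibration onto a torus bundle over an abelian variety; they are \'etale on the base
and birational on the fibres. In dimension at least four the proof uses two recent preprints, on
the abundance and abelianity conjectures. Independently of these, we deduce Veselov's conjecture
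on commuting polynomial maps of $\C^n$, for proper maps whose iterates preserve no common fibration.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a \textit{variety}, a word reserved here for irreducible complex algebraic varieties,
and let $n$ be its dimension. A \textit{commuting pair} on $X$ consists of two dominant rational
maps $f,g\colon X\dashrightarrow X$ such that $f\circ g=g\circ f$. The \textit{degree} of such a
map is the number of preimages of a general point. Following work of Fatou and Julia, Ritt
\cite{Ritt} classified the commuting pairs on the line. In modern terms (see \cite{Ere}), his
result reads:

\begin{thmno}
Let $f,g$ be commuting self-maps of $\mathbb{P}^1$ of degree at least $2$, without common iterate.
Then $\mathbb{P}^1$ is birational to the quotient by a finite group of a curve $N$, which is $\C^*$
or an elliptic curve, and $f,g$ are induced by finite \'etale self-maps of $N$.
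\end{thmno}

Dinh and Sibony \cite[Th\'eor\`eme 1.1]{DS} found an analog for projective spaces:

\begin{thmno}
Two commuting holomorphic self-maps of $\mathbb{P}^n$ with multiplicatively independent degrees
are induced by affine maps of $\C^n$, through a holomorphic map $\C^n\to\mathbb{P}^n$ whose fibres
are the orbits of a discrete affine group.
\end{thmno}

Ji, Song and Xie \cite[Section 4]{JSX} extended this theorem to polarized endomorphisms of normal
projective varieties. For endomorphisms of $\mathbb{P}^2$ there are explicit lists, due to Dinh
\cite{Dinh}, Dinh and Sibony \cite{DS} and Kaufmann \cite{Kau}. Nie and Zhao \cite{NieZhao} treated
commuting skew products on ruled surfaces. Thus the maps in these classifications are either regular
and polarized, or fibred in lines. This leaves out even most polynomial maps of $\C^n$. For those,
Veselov \cite[p.~212]{Ves} conjectured that non-trivial commutation comes only from the
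Chebyshev maps attached to root systems.

Our aim is to treat arbitrary commuting pairs. The maps $(p(x),y)$ and $(x,q(y))$ commute for all
$p,q$, so Ritt's hypothesis has to be imposed on the quotients of $X$ as well. Borrowing a term from
smooth dynamics, we say that the pair has a \textbf{rank one factor} if there is a non-constant
rational function $x$ on $X$ such that
\[
   x\circ f^a\circ g^b=x\circ f^c\circ g^d \quad\text{for some } (a,b)\neq(c,d) \text{ in }
   \Z_{\geq0}^2 .
\]
A \textbf{torus bundle} will be a principal $(\C^*)^r$-bundle over an abelian variety, where fibre
and base are allowed to be points. Our main result is (see Theorem \ref{thm:main}):

\begin{introthm}\label{thm:A}
Let $(f,g)$ be a commuting pair on $X$ without rank one factor. Then $f$ and $g$ lift to a finite
Galois cover $Y\dashrightarrow X$ which has a dominant rational map $\pi\colon Y\dashrightarrow N$,
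with irreducible general fibres, onto a torus bundle. The lifts and the deck transformations induce
finite \'etale self-maps of $N$, and they are birational between the fibres of $\pi$.
\end{introthm}

So the failure of $f$ and $g$ to be invertible is entirely accounted for by isogenies. The theorem
says nothing about the birational maps between the fibres, and it is empty when $f$ and $g$ are
both birational. At the other extreme, if the degree of $f$ exceeds its other dynamical degrees,
then $X$ is birational to a finite quotient of $N$ (see Corollary \ref{cor:large}).

At one point (Proposition \ref{prop:central}) the proof uses the following two statements, for
varieties of dimension at most $n$.
\begin{itemize}
\item[(M)] A smooth projective variety which is not uniruled has non-negative Kodaira dimension.
A projective klt pair $(Z,\Delta)$ with rational boundary and Kodaira dimension $0$ has a minimal
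model $(Z',\Delta')$ with $K_{Z'}+\Delta'\sim_\Q0$.
\item[(Ab)] A smooth projective variety of Kodaira dimension $0$ has a virtually abelian
fundamental group.
\end{itemize}
Both are classical up to dimension three \cite{KMM,NS}. In general, (M) follows by \cite{Has} from
non-vanishing and log abundance, which are proved in the preprint \cite{OAI1}, and (Ab) is proved
in the preprint \cite{OAI2}. \textit{For $n\geq4$, Theorem \ref{thm:A} depends on these two
preprints.} The next result does not (see Theorem \ref{thm:veselov}):

\begin{introthm}\label{thm:B}
Let $f,g$ be commuting proper polynomial self-maps of $\C^n$, with $n\geq2$ and $\deg f\geq2$.
Assume that $g^q\neq f^p$ for all $q\geq1$ and $p\geq0$, and that no iterates $f^k,g^k$ preserve a
common fibration. Then $\C^n\simeq T/W$, where $T$ and $W$ are a maximal torus and the Weyl group of
a simply connected simple group. Moreover, some iterates of $f$ and $g$ are induced by maps
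$t\mapsto z\,t^d$ of $T$, with $z$ central.
\end{introthm}

This is Veselov's conjecture for pairs which cannot be decomposed. Some such restriction is needed,
as products and homogeneous lifts of commuting rational functions show.

\medskip
The paper is divided into two parts. In Part \ref{sec:tower} we attach to the pair an infinite
Galois extension of $\C(X)$, the \textit{tower of preimages}. By studying the action of $f$ and $g$
on divisorial valuations, we prove that it is branched along finitely many divisors. In Part
\ref{sec:unif} we prove that its Galois group is virtually nilpotent of class at most two, and we
build $N$ from this group.

Several ideas come from earlier work. Orbifolds and Galois closures were used on curves by Eremenko
\cite{Ere} and Pakovich \cite{Pak}, and the outcome of Part \ref{sec:tower} plays the role of the
invariant orbifold of \cite[Corollaire 1.3]{DS}. The stabilization of degrees in Lemma
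\ref{lem:confined} is the limit degree of difference algebra \cite{Cohn}. Proposition
\ref{prop:gen} is an elementary substitute for the factorization theorem of Willis \cite{Wil}. The
last case of Theorem \ref{thm:finite} imitates the use of singular directions in the rigidity theory
of higher rank actions, as in Katok and Spatzier \cite{KS}.

\section{Ramification of the tower of preimages}\label{sec:tower}

In this part $(f,g)$ is a commuting pair without rank one factor on $X$, which we take smooth and
projective. The first three sections prepare the proof of Theorem \ref{thm:finite}, the only result
of this part which is needed later.

\subsection{The tower of preimages and its places}

In this section we define the tower (see Definition \ref{def:tower}), and we organize its valuations
into homogeneous spaces of a locally compact group.

\medskip
Let $\boxed{K}=\C(X)$, with algebraic closure $\boxed{\Omega}$. We write also $f,g$ for the
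embeddings of $K$ into itself given by pull-back, and we set $\boxed{h}=fg$. Extend $h$ to an
automorphism of $\Omega$ and put $\boxed{\tK}=\bigcup_{j\geq0}h^{-j}K$. The rules
$f(h^{-j}x)=h^{-j}(fx)$ and $g(h^{-j}x)=h^{-j}(gx)$ define an action on $\tK$ of the free abelian
group $\boxed{\Gamma}$ with basis $f,g$. Let $\Gamma^+$ be the monoid generated by $f$ and $g$. For
$\eta\in\Gamma$, we denote by $\hat\eta$ any extension of $\eta$ to $\Omega$. Since $h^jx\in K$ for
$x\in\tK$ and $j$ large, our hypothesis means that:
\begin{equation}\label{eq:star}
  \text{no } \gamma\in\Gamma\setminus\{1\} \text{ fixes a non-constant element of } \tK .
\end{equation}

\begin{defi}\label{def:tower}
Let $\boxed{\cU}=\bigcup_{j\geq0}\Gal(\Omega/h^jK)$, with the locally compact topology for which
these subgroups are compact and open. The \textbf{tower of preimages} $\boxed{E}$ is the compositum
of the fields $u\tK$, for $u\in\cU$.
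\end{defi}

The extension $E/K$ is Galois. Every $\hat\eta$ normalizes $\cU$, hence $\hat\eta E=E$.

Let $\boxed{\cD}$ be the set of divisorial valuations of $K$, up to scaling. It contains the prime
divisors of $X$. Each $\eta\in\Gamma^+$ induces a surjective finite-to-one map
$v\mapsto\eta(v)=v\circ\eta$ of $\cD$. We say that $v$ and $v'$ are in the same \textbf{class} if
$h^j(v)=h^j(v')$ for some $j\geq 0$.

\begin{defi}
A \textbf{place} is a valuation $w$ of $\Omega$, up to scaling, whose restriction to $K$ is
divisorial. Its \textbf{states} are the elements $\boxed{w_\eta}=w\circ\eta|_K$ of $\cD$, for
$\eta\in\Gamma$.
\end{defi}

The group $\cU$ acts on places by composition. The extensions of a valuation to a Galois extension
are conjugate, so an orbit $\Xi$ consists of all the places $w$ for which $w_1$ lies in a given
class. The maps $w\mapsto w\circ\hat\eta$ permute the orbits. Thus $\Gamma$ acts on the set of
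classes, compatibly with the action of $\Gamma^+$ on $\cD$.

An orbit $\Xi$ is a locally compact space. A basis of compact open sets is obtained by prescribing
the restriction of $w$ to a finite extension of $K$. A subset is relatively compact if and only if
$w_1$ takes finitely many values on it. Both $\cU$ and the stabilizer of a place are increasing
unions of compact open subgroups, hence they are unimodular. Therefore $\Xi$ has a $\cU$-invariant
Radon measure, unique up to a factor. If $\gamma\in\Gamma$ fixes the class of $\Xi$, then
$\hat\gamma$ multiplies this measure by a constant.

We will use two standard facts. If $M_1,M_2\subset\Omega$ are algebraic and linearly disjoint over
$M_0\supset h^jK$, then $\Gal(\Omega/M_0)=\Gal(\Omega/M_1)\Gal(\Omega/M_2)$. Consequently, valuations
of $M_1$ and $M_2$ which agree on $M_0$ have a common extension. Secondly, by Abhyankar's lemma, the
value group of a compositum of algebraic extensions of $h^jK$ is the sum of their value groups. In
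particular:
\begin{equation}\label{eq:crit}
  \text{if } w(u\tK^*)\subset w(K^*) \text{ for all } u\in\cU,
  \text{ then } w_1 \text{ is unramified in } E .
\end{equation}

\subsection{Confined places}

In this section we translate \eqref{eq:star} into a property of places (see Lemma
\ref{lem:confined}). We rely on the following theorem of Bell, Moosa and Topaz
\cite[Theorem 1.1]{BMT}, which extends to correspondences a theorem of Cantat \cite{Can}.

\begin{thm}\label{thm:BMT}
Let $\phi_1,\phi_2\colon Z\to X'$ be dominant morphisms of varieties. If infinitely many
hypersurfaces $D\subset X'$ satisfy $\phi_1^{-1}(D)=\phi_2^{-1}(D)$ as schemes, then
$x\circ\phi_1=x\circ\phi_2$ for some non-constant $x\in\C(X')$.
\end{thm}

\begin{defi}
Let $\gamma\in\Gamma$. A place is \textbf{$\gamma$-confined} if it belongs to an open and
relatively compact subset $R$ of its orbit such that $R\circ\hat\gamma=R$ for some extension
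$\hat\gamma$.
\end{defi}

\begin{lem}\label{lem:confined}
If $\gamma\neq1$, then only finitely many prime divisors of $X$ are states of $\gamma$-confined
places.
\end{lem}

\begin{proof}
If $w$ is $\gamma$-confined then so is $w\circ\hat\eta$, because $\hat\eta^{-1}\hat\gamma\hat\eta$
extends $\gamma$. It is therefore enough to consider the states $w_1$.

Let $K_{[a,b]}$ be the compositum of the fields $\gamma^iK$, for $a\leq i\leq b$. The degree
$[K_{[0,i+1]}:K_{[0,i]}]$ does not increase with $i$, so it is constant for $i\geq c$. Put
$L=K_{[0,c]}$ and $L_{[a,b]}=K_{[a,b+c]}$. Comparing degrees, we see that:
\begin{equation}\label{eq:markov}
   L_{[a,b]} \text{ and } L_{[b,b']} \text{ are linearly disjoint over } \gamma^bL,
   \text{ for } a\leq b\leq b' .
\end{equation}
Consider the oriented graph whose vertices are the divisorial valuations of $L$, and in which each
divisorial valuation $e$ of $L_{[0,1]}$ is an edge from $e|_L$ to $e\circ\gamma|_L$. Let $R$ be a
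non-empty set as in the definition. We claim that the finite set $S=\{w|_L: w\in R\}$ is a union of
connected components of this graph.

Take $w\in R$ and an edge $e$ starting at $w|_L$. Choose a finite extension $M$ of $L$ such that $R$
contains every place which agrees with $w$ on $M$. The degree $[ML_{[-a,a]}:L_{[-a,a]}]$ is constant
for $a$ large. Fix such an $a$ and replace $M$ by $ML_{[-a,a]}$. Then $M$ is linearly disjoint over
$L_{[-a,a]}$ from every $L_{[-a',a']}$ with $a'\geq a$.

The set $R$ has finite positive measure, so $\hat\gamma$ preserves the measure. By Poincar\'e
recurrence, there are a place $w'$ agreeing with $w$ on $M$ and an integer $b\geq a$ such that
$w'\circ\gamma^b|_L=w|_L$. By \eqref{eq:markov}, some valuation of $L_{[-a,b+1]}$ equals $w'$ on
$L_{[-a,b]}$ and $e\circ\gamma^{-b}$ on $L_{[b,b+1]}$. It extends to a place $w''$ which agrees with
$w$ on $M$. Then $w''\circ\hat\gamma^{b+1}$ lies in $R$, and its restriction to $L$ is the end of
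$e$. Edges ending at $w|_L$ are treated in the same way, with $b\leq-a$. This proves the claim.

Choose smooth varieties $X'$ and $Z$ with function fields $L$ and $L_{[0,1]}$, such that the
inclusion and $\gamma$ define \'etale morphisms $\phi_1,\phi_2\colon Z\to X'$. If $D$ is the union of
the prime divisors of $X'$ lying in one finite component of the graph, then
$\phi_1^{-1}(D)=\phi_2^{-1}(D)$. By Theorem \ref{thm:BMT} and \eqref{eq:star}, only finitely many
prime divisors of $X'$ lie in finite components. Finally, for all but finitely many prime divisors
of $X$, every extension to $L$ is a prime divisor of $X'$.
\end{proof}

\subsection{A system of generators of the group $\cU$}

In this section we prove that $\cU$ is generated by subgroups attached to the rational directions of
$\Gamma$. For $\gamma\neq1$, let $\boxed{\cU_\gamma}$ be the group of the elements of $\cU$ which,
for some $j\geq0$, fix pointwise all the fields $\gamma^mh^jK$, $m\in\Z$.

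\begin{prop}\label{prop:gen}
The subgroups $\cU_\gamma$ generate $\cU$.
\end{prop}

Call a field $K\subset F\subset\tK$ \textbf{admissible} if it is stable under $f$ and $g$ and if
$\delta(F)=[F:hF]$ is finite. Let $F_1\subset\tK$ be a finite extension of such an $F$, stable under
$f$ and $g$. Then $[F_1:\eta F_1]=[F:\eta F]$ for $\eta\in\Gamma^+$, and $h^cF_1\subset F$ for some
$c$.

\begin{lem}\label{lem:edge}
Let $F$ be admissible with $\delta=\delta(F)>1$. There are $\gamma\neq1$ and an admissible finite
extension $F_1$ of $F$ such that $\gamma F_1\subset F_1$ and $\gamma^mh^{-1}F_1\not\subset F_1$ for
all $m\geq1$.
\end{lem}

\begin{proof}
For real $t\geq0$, let $F(t)$ be the compositum of the fields $g^qh^{-p}F$ with $q\geq0$ and
$0\leq p\leq tq$. It is stable under $f$, $g$ and these elements $g^qh^{-p}$. If it is finite over
$F$, then $\delta^p\leq[F:gF]^q\leq\delta^q$ for all such $p,q$, so $t\leq1$. As $F(0)=F$, we may
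define
\[ t_0=\sup\{t: [F(t):F]<\infty\}\in[0,1]. \]
If an admissible finite extension $F_1$ of $F$ is stable under $g^qh^{-p}$, with $q\geq1$ and
$p\geq0$, then $F(p/q)\subset h^{-p}F_1$. Therefore, in that situation:
\begin{equation}\label{eq:slope}
   p/q\leq t_0 .
\end{equation}

Choose integers $q\geq1$ and $p\geq qt_0$ with $\delta^{\,p-qt_0}<2$, and set $\gamma=g^qh^{-p}$.
Choose $t\leq t_0$ such that $F(t)$ is finite over $F$ and $\delta^\varepsilon<2$, where
$\varepsilon=p-qt$. The compositum $F\cdot\gamma F\cdots\gamma^mF$ lies in
$h^{-\lceil\varepsilon m\rceil}F(t)$, so its degree over $F$ is $o(2^m)$. Hence it takes the same
value $F_1$ for two consecutive values of $m$. This field is stable under $f$, $g$ and $\gamma$. By
\eqref{eq:slope}, it is not stable under $\gamma^mh^{-1}=g^{qm}h^{-pm-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen}]
The group $\cU'$ generated by the $\cU_\gamma$ is normalized by $\hat h$. So it suffices to prove
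that $\Gal(\Omega/F)\subset\cU'$ for every admissible $F$, and then to take $F=K$. We argue by
induction on $\delta(F)$. If $\delta(F)=1$, then $F=\tK$ and the inclusion is clear.

Otherwise, apply Lemma \ref{lem:edge}. As $\Gal(\Omega/F)\subset\Gal(\Omega/h^cF_1)$, we may replace
$F$ by $F_1$. For fixed $k\geq1$, the finite extensions $F\cdot\gamma^mh^{-k}F$ of $F$ decrease with
$m$. Let $M_k$ be their eventual value and let $M$ be the increasing union of the $M_k$. It is
stable under $f$ and $g$, and $M=F\cdot hM$. Moreover $hF\subsetneq hM_1\subset F\cap hM$. Hence
\[ [M:hM]\leq[F:hM_1]<\delta(F), \]
and $\Gal(\Omega/M)\subset\cU'$ by induction.

For $i\geq0$ we have $M_k=F\cdot\gamma^iM_k$, that is, $\gamma^{-i}M_k=\gamma^{-i}F\cdot M_k$. This
field has degree $[M_k:F]$ over $\gamma^{-i}F$. So $M$ is linearly disjoint over $F$ from
$F'=\bigcup_i\gamma^{-i}F$, and $\Gal(\Omega/F)=\Gal(\Omega/F')\Gal(\Omega/M)$. The first factor lies
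in $\cU_\gamma$, because $F'$ contains all the fields $\gamma^mK$.
\end{proof}

\subsection{Finiteness of the branch locus}

In this section we prove the main result of Part \ref{sec:tower}. We make $\cD$ into a graph, and we
examine the components which remain once finitely many bad vertices are removed.

\begin{thm}\label{thm:finite}
Only finitely many prime divisors of $X$ are ramified in $E$.
\end{thm}

\begin{proof}
Join each $v\in\cD$ to $f(v)$, $g(v)$ and $h(v)$. The resulting graph is locally finite. Each of
the three maps restricts to a finite \'etale morphism between dense open subsets of $X$. Let $\cT$
be the finite set of the prime divisors which miss one of these six open sets.

Let $\cB$ be a connected component of $\cD\setminus\cT$ which contains a prime divisor of $X$. Then
$\cB$ consists of prime divisors of $X$, and $v(K^*)=v(\eta K^*)$ for each of its edges
$(v,\eta(v))$. Since $\hat\eta E=E$, either all the elements of $\cB$ are ramified in $E$, or none is.

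Call a class \textit{special} if it meets $\cT$. Suppose that $\cB$ meets a class $c$ such that no
$h^jc$, $j\in\Z$, is special. Let $w_1\in\cB\cap c$ and $u\in\cU$. The states $(w\circ u)_{h^j}$ avoid
$\cT$ and equal $w_{h^j}$ for large $j$, so they all lie in $\cB$. Hence $w(uh^jK^*)=w(K^*)$ for all
$j\in\Z$, and $\cB$ is unramified by \eqref{eq:crit}. This applies to every $\cB$ which is not
adjacent to $\cT$.

Finitely many components are adjacent to $\cT$. So it remains to prove that $\cB$ is unramified,
assuming that it is infinite and that:
\begin{equation}\label{eq:special}
  \text{the $\langle h\rangle$-orbit of every class meeting $\cB$ contains a special class.}
\end{equation}
Let $\cO$ be the component of $\cD$ containing $\cB$. Its classes form a single orbit
$\Gamma/\Gamma_0$.

\medskip\noindent
$\bullet$ \textbf{Assume that $\Gamma/\Gamma_0$ is infinite.} If $\cB$ has infinite intersection
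with a class, the same holds for the neighbouring classes, hence for all the classes of $\cO$. So in
any case $\cB$ meets infinitely many classes. Given $k$, we may choose one of them, $c$, such that
none of $c,gc,\dots,g^kc$ is special. Then they all meet $\cB$. For $k$ large, \eqref{eq:special}
puts two of them in the same $\langle h\rangle$-orbit. Thus $\Gamma_0$ contains an element
$\gamma=g^qh^{-p}$ with $q\geq1$. As $\Gamma/\Gamma_0$ is infinite, $\langle h\rangle$ acts freely on
it.

By \eqref{eq:special} again, there is a class $c$ such that infinitely many $h^jc$ meet $\cB$. Let
$\Xi$ be the corresponding orbit of places. Choose $j_0$ such that $h^jc$ is not special for
$|j|\geq j_0$, and set
\[ \Xi^\pm=\{w\in\Xi: w_{h^{\pm j}}\in\cB\}, \]
which does not depend on $j\geq j_0$. These two sets are open and one of them is non-empty. For
$|j|$ large, the states $w_{h^j}$ and $w_{\gamma h^j}$ are joined by a path of states of $w$ which
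avoids the special classes. So $\Xi^+$ and $\Xi^-$ are $\hat\gamma$-invariant. Any two places of
$\Xi$ have the same state at $h^j$ for $j$ large, so $\Xi^+$ is empty or equal to $\Xi$. Define
\[
  R=\begin{cases}
     \Xi^- & \text{if } \Xi^+=\emptyset,\\
     \{w\in\Xi: w(\tK^*)\neq w(h^{j_0}K^*)\} & \text{if } \Xi^+=\Xi .
  \end{cases}
\]
The set $R$ is open. It is $\hat\gamma$-invariant, in the second case because
$w(h^{j_0}K^*)=w(h^jK^*)=w(\gamma h^jK^*)$ for $j$ large. For $w\in R$, the path $(w_{h^j})_{j\in\Z}$
cannot stay in $\cB$, so it meets $\cT$ at an index $|j|<j_0$. Hence $R$ is relatively compact, and
its places are $\gamma$-confined. But each of them has infinitely many distinct states in $\cB$. By
Lemma \ref{lem:confined}, $R$ is empty.

So we are in the second case, and $w(u\tK^*)=w(h^{j_0}K^*)$ for all $w\in\Xi$ and $u\in\cU$. By
\eqref{eq:crit}, applied to $w\circ\hat h^{j_0}$, the component $\cB$ is unramified.

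\medskip\noindent
$\bullet$ \textbf{Assume that $\Gamma/\Gamma_0$ is finite}, of order $k$. For $v\in\cO$, there is a
$j$ such that $h^jf^k(v)=h^jg^k(v)=h^j(v)$. The finite set $\{v':h^j(v')=h^j(v)\}$ is then stable
under $f^k$ and $g^k$, so the $\Gamma^+$-orbit of $v$ is finite. Also, a class contains at most one
$h$-periodic element. Hence there is a finite $\Gamma^+$-stable set $\cP\subset\cO$ which contains
$\cT\cap\cO$ and the $h$-periodic elements of $\cO$.

Suppose that a place $w$ has a state in $\cB\setminus\cP$. The set $\{\eta:w_\eta\notin\cP\}$ is
stable under multiplication by $f^{-1}$ and $g^{-1}$, so it is connected. Therefore:
\begin{equation}\label{eq:deep}
   w_\eta\in\cB \quad\text{and}\quad w(\eta K^*)=w(\tK^*) \qquad\text{whenever } w_\eta\notin\cP .
\end{equation}
For such an $\eta$, the states $w_{\eta h^{-j}}$, $j\geq0$, are pairwise distinct. By Lemma
\ref{lem:confined}, $w$ is not $\gamma$-confined for any $\gamma\neq1$.

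Choose $w^0$ with $w^0_1\in\cB\setminus\cP$ and $w^0(K^*)=\Z$. Represent the places of its orbit
$\Xi$ by the valuations $w^0\circ u$. Let $\Theta$ be the set of those which have a state in
$\cB\setminus\cP$ and satisfy $w(\tK^*)=\Z$. By \eqref{eq:deep}, it is open and non-empty.

Let $\gamma\in\Gamma_0\setminus\{1\}$. For a finite subset $S$ of the countable set $\cO$, the places
of $\Xi$ such that $w_{\gamma^m}\in S$ for all $m\in\Z$ form a compact $\hat\gamma$-invariant set.
Its interior consists of $\gamma$-confined places, so it misses $\Theta$. By Baire's theorem, the
states $w_{\gamma^m}$ take infinitely many values for $w$ in a dense subset of $\Theta$.

Take such a $w$, and let $u\in\cU_\gamma$ fix all the fields $\gamma^mh^jK$. Some $w_{\gamma^mh^j}$
lies outside $\cP$, and $w\circ u$ agrees with $w$ on $\gamma^mh^jK$. By \eqref{eq:deep}, we get
$w\circ u\in\Theta$. So the closure of $\Theta$ is invariant under $\cU_\gamma$. As
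$\cU_\gamma\subset\cU_{\gamma^k}$, this holds for every $\gamma\in\Gamma\setminus\{1\}$. By Proposition
\ref{prop:gen}, $\Theta$ is dense in $\Xi$.

For $x\in\tK^*$, the function $w\mapsto w(x)$ is locally constant on $\Xi$ and integral on $\Theta$.
So it is integral everywhere, and \eqref{eq:crit} shows that $\cB$ is unramified.
\end{proof}

\section{Uniformization by torus bundles}\label{sec:unif}

We keep the hypotheses and notations of Part \ref{sec:tower}. We first determine the Galois group of
the tower, then we realize it geometrically. The last section contains the applications and
examples.

\subsection{The Galois group of the tower}

In this section we lift the dynamics to finite levels of the tower. Then we prove that an open
subgroup of $\Gal(E/K)$ is a central extension of an abelian group (see Proposition
\ref{prop:central}).

\medskip
By Theorem \ref{thm:finite} and the purity of the branch locus, $E$ is unramified over a dense open
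subset of $X$. So $\Gal(E/K)$ is topologically finitely generated, and the intersection
$\boxed{G_m}$ of its open subgroups of index at most $m$ is open. Let $\boxed{F_m}$ be the fixed
field of $G_m$.

Let $\boxed{\Sigma}$ be the monoid of the automorphisms of $E$ whose restriction to $K$ belongs to
$\Gamma^+$. It contains $\Gal(E/K)$ and $\hat f,\hat g,\hat h$. Each $u\in\Sigma$ defines an injective
endomorphism $u_\#\colon\sigma\mapsto u^{-1}\sigma u$ of $\Gal(E/K)$. The preimage of a subgroup of
index at most $m$ has index at most $m$. So $u_\#G_m\subset G_m$ and $uF_m\subset F_m$. Moreover:
\begin{equation}\label{eq:index}
   [G_m:u_\#G_m]=[F_m:uF_m]=[K:uK].
\end{equation}
If $\hat h^k$ fixes $x\in E$, then $h^k$ fixes the minimal polynomial of $x$ over $K$. Thus, by
\eqref{eq:star}:
\begin{equation}\label{eq:noper}
   \text{the } \hat h\text{-periodic elements of } E \text{ are constant.}
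\end{equation}

Besides (M) and (Ab), we will use the following four theorems.
\begin{enumerate}
\item A dominant rational self-map of a smooth projective variety acts with finite order on the base
of its Iitaka fibration \cite[Theorem A]{NZ}.
\item In an infinite sequence of finite covers of a klt variety, each dominating the previous one,
Galois over the base and \'etale in codimension one, all but finitely many steps are \'etale
\cite[Theorem 1.1]{GKP}.
\item The Albanese map of a smooth projective variety of Kodaira dimension $0$ is surjective with
connected fibres \cite{Kaw}.
\item A finite group acting faithfully on a rationally connected variety has an abelian subgroup
whose index is bounded in terms of the dimension (\cite[Theorem 1.8]{PS} and \cite{Bir}).
\end{enumerate}

\begin{prop}\label{prop:central}
Put $F=F_m$ and $G=G_m$, with $m$ large enough. Let $Y$ be a smooth projective model of $F$, with a
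simple normal crossings divisor $\bigcup D_i$ outside which $E$ is unramified. Then the Albanese map
$\alpha\colon Y\to A$ is surjective with connected fibres, and $G$ has a closed central subgroup $C$
such that:
\begin{enumerate}
\item[(a)] the homomorphism $\pi_1(Y\setminus\bigcup D_i)\to G/C$ factors through $\pi_1(A)$;
\item[(b)] $C$ is topologically generated by the images $\tau_i$ of the meridians of the $D_i$;
\item[(c)] $u_\#C=C\cap u_\#G$ for all $u\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z_m$ be a smooth projective model of the base of the maximal rationally connected fibration of
$F_m$, and let $B_m\subset F_m$ be its function field. This field is algebraically closed in $F_m$,
and it is functorial for dominant maps \cite[IV.5]{Kol}. The variety $Z_m$ is not uniruled
\cite{GHS}. We consider only indices $m\geq m_0$, for which $\dim Z_m$ is constant. The field
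$B=\bigcup B_m$ is algebraically closed in $E$, and $uB=B$ for all $u\in\Sigma$. So the groups
$C_m=\Gal(E/F_mB)$ satisfy (c). We have $G_m/C_m=\Gal(B/B_m)$, and $C_{m'}=C_m\cap G_{m'}$ for
$m'\geq m$.

\medskip\noindent
$\bullet$ \textbf{The base.} If $B=\C$, then $A=0$ and (a) is obvious. Suppose that $B\neq\C$. By
(M), by theorem (1) and by \eqref{eq:noper}, every $Z_m$ has Kodaira dimension $0$. As $Y$ and $Z_m$
have the same Albanese variety, the assertion about $\alpha$ follows from theorem (3).

Finitely many prime divisors of $Z_{m_0}$ are ramified in $B$, by Theorem \ref{thm:finite} and the
generic smoothness of the fibration. Choose $m_1$ such that they are all ramified in $B_{m_1}$. We
may assume that $\Gal(B_{m_1}/B_{m_0})$ acts regularly on $Z_{m_1}$. The quotient, with its usual
branch divisor $\sum(1-1/e_D)D$, is a klt pair of Kodaira dimension $0$. Let $(Z',\Delta')$ be its
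minimal model, given by (M).

Let $\omega\neq0$ be a $k$-canonical form on $Z_{m_0}$. It is regular along every divisorial
valuation, and it vanishes along those which are exceptional over $Z_{m_0}$. On $Z'$, the divisor
$\operatorname{div}(\omega)+k\Delta'$ is effective and $\Q$-linearly trivial, so both its terms are
zero. Hence every prime divisor of $Z'$ is a prime divisor of $Z_{m_0}$ which is unramified in
$B_{m_1}$, and therefore in $B$. By theorem (2), for $m$ large, $B$ is unramified over the
normalization of $Z'$ in $B_m$, hence over $Z_m$.

By (Ab), the image of $\pi_1(Z_m)$ in $\Gal(B/B_m)$ is a finitely generated virtually abelian group.
Increasing $m$, we make it abelian and then torsion-free. This gives (a).

\medskip\noindent
$\bullet$ \textbf{The fibre.} Let $\bar B$ be the algebraic closure of $B$. Then
$C_m=\Gal(E\bar B/F_m\bar B)$, and $F_m\bar B$ is the function field of the geometric generic fibre
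of the fibration. This fibre is rationally connected, hence simply connected, and $E\bar B$ is
ramified along finitely many of its prime divisors. So $C_m$ is topologically finitely generated, and
it is generated as a closed normal subgroup by the meridians of these divisors.

The groups $C_m/C_{m'}$ act faithfully on rationally connected varieties. By theorem (4) and finite
generation, $C_m$ has an open abelian subgroup. Increasing $m$, we make $C_m$ abelian. It is then
generated by finitely many meridians, which $G_m$ permutes by conjugation. So it is centralized by
$G_{m'}$ for $m'$ large. At such a level, $C=C_{m'}$ is central and satisfies (b).
\end{proof}

\subsection{Construction of the torus bundle}

In this section we prove Theorem \ref{thm:A}. We first turn the characters of $C$ into divisors on
$Y$. Then we use a lattice of such divisors to map $Y$ to a torus bundle over $A$.

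\medskip
Each $u\in\Sigma$ defines a dominant rational self-map $\varphi_u$ of $Y$, and a finite \'etale
self-map $u_A$ of $A$ such that $\alpha\circ\varphi_u=u_A\circ\alpha$. Let $\Div$ be the direct limit,
under pull-back, of the groups of divisors of the smooth projective models of $F$. Let
$\boxed{\Div_A}$ be the subgroup of the divisors which are linearly equivalent to a pull-back from
$A$. The monoid $\Sigma$ acts on both groups by the injective maps $\varphi_u^*$.

For a prime $\ell$, let $V_\ell$ be the space of continuous homomorphisms $\chi\colon C\to\Q_\ell$.
By (b), the following map is injective:
\[ \res\colon V_\ell\to\Div\otimes\Q_\ell,\qquad \res(\chi)=\sum_i\chi(\tau_i)D_i . \]

\begin{lem}\label{lem:res}
One has $\res(\chi\circ u_\#)=\varphi_u^*\res(\chi)$ for $u\in\Sigma$, and
$\res(\chi)\in\Div_A\otimes\Q_\ell$.
\end{lem}

\begin{proof}
Let $v$ be a divisorial valuation of $F$ with value group $\Z$. As $\bigcup D_i$ has normal
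crossings, the meridian of $v$ maps to $\tau_v=\prod\tau_i^{v(D_i)}$. So the coefficient of
$\res(\chi)$ at $v$ is $\chi(\tau_v)$. If $v\circ u=e\,v'$, where $v'$ has value group $\Z$, then
$u_\#\tau_v=\tau_{v'}^e$. This proves the first assertion.

Since $C$ is central and $G/C$ is abelian, $\chi([\,\cdot\,,\cdot\,])$ is an alternating form on
$G/C$. By (a), it defines a class $\theta\in H^2(A,\Q_\ell)$. Let $S$ be a closed connected oriented
real surface mapped to $Y$ transversally to $\bigcup D_i$, with standard generators $a_j,b_j$. The
defining relation of the fundamental group of the punctured surface gives, for suitable orientations,
\[ \sum_i\chi(\tau_i)\,(D_i\cdot S)=\sum_j\chi([a_j,b_j])=\langle\alpha^*\theta,S\rangle . \]
So $\res(\chi)$ has cohomology class $\alpha^*\theta$. It is therefore a $\Q_\ell$-linear combination
of $\Q$-divisors whose classes lie in $\alpha^*H^2(A,\Q)$. These belong to $\Div_A\otimes\Q$, because
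$\alpha^*$ is an injective morphism of Hodge structures and induces an isomorphism on
$\operatorname{Pic}^0$.
\end{proof}

\begin{lem}\label{lem:lattice}
There is a finitely generated $\Sigma$-stable subgroup $\boxed{\Lambda}$ of $\Div_A$ such that no
eigenvalue of $\hat h$ on $\Lambda$ is an algebraic unit, and
\[ \deg h\leq\deg(\hat h_A)\cdot|\det(\hat h|_\Lambda)| . \]
\end{lem}

\begin{proof}
Let $Q$ be the smallest subspace of $\Div_A\otimes\Q$ such that $\res(V_\ell)\subset Q\otimes\Q_\ell$
for all $\ell$. It is contained in $\bigoplus\Q D_i$. Its preimage under $\varphi_u^*$ has the same
property, so $Q$ is $\Sigma$-stable. So is the lattice $Q\cap\Div_A$.

By \eqref{eq:index} and (c), $\deg h$ is the product of the indices of $\hat h_\#(G/C)$ in $G/C$ and
of $\hat h_\#C$ in $C$. By (a), the first is at most $\deg\hat h_A$. As $\hat h_\#$ is injective, the
second equals
\[ \prod_\ell|\det(\hat h|_{V_\ell})|_\ell^{-1}\leq\prod_\ell|\det(\hat h|_Q)|_\ell^{-1}
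   =|\det(\hat h|_Q)| . \]

The subgroup of $\operatorname{GL}(Q)$ generated by $\Sigma$ contains the finite image of $\Gal(F/K)$
as a normal subgroup. The quotient is abelian, generated by $\hat f$ and $\hat g$. So some power of
$\hat h$ is central in this group. Hence the sum of the generalized eigenspaces of $\hat h$ for the
eigenvalues which are not units is $\Sigma$-stable. It is defined over $\Q$, and we take for
$\Lambda$ its intersection with $\Div_A$.
\end{proof}

Write a basis of $\Lambda$ as $\operatorname{div}(s_1),\dots,\operatorname{div}(s_r)$, where $s_i$ is
a rational section of $\alpha^*L_i$ and $L_i$ is a line bundle on $A$. Let $\boxed{N_0}$ be the fibre
product over $A$ of the $L_i$ deprived of their zero sections. It is a principal bundle under the
torus $T_0$ with character group $\Lambda$, and the $s_i$ define a rational map
$\pi_0\colon Y\dashrightarrow N_0$.

If $\varphi_u^*\operatorname{div}(s_i)=\sum_jm_{ij}\operatorname{div}(s_j)$, there is an isomorphism
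$u_A^*L_i\simeq\bigotimes_jL_j^{m_{ij}}$ which matches the sections, because $\alpha$ has connected
fibres. We get a finite \'etale self-map $u_0$ of $N_0$ such that
\begin{equation}\label{eq:degN}
   \pi_0\circ\varphi_u=u_0\circ\pi_0,\qquad \deg u_0=\deg(u_A)\cdot|\det(u|_\Lambda)| .
\end{equation}

\begin{lem}\label{lem:noinv}
No non-empty hypersurface $D$ of $A$ or of $N_0$ contains its preimage under the map induced by
$\hat h$.
\end{lem}

\begin{proof}
Counting irreducible components shows that $D$ equals its preimage. If $D\subset A$, divide $A$ by
the identity component of the stabilizer of $D$. On the quotient, $\hat h_A$ preserves an ample
divisor, so it has finite order. This contradicts \eqref{eq:noper}.

If $D\subset N_0$, it is invariant under the kernels of the isogenies of $T_0$ induced by the powers
of $\hat h$. The characters which kill all these kernels form the group $\bigcap_j\hat h^j\Lambda$.
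As $\hat h$ is bijective on this group and has no unit eigenvalue, the group is zero. So $D$ is
$T_0$-invariant, and we are back in the first case.
\end{proof}

\begin{lem}\label{lem:dominant}
The map $\pi_0$ is dominant.
\end{lem}

\begin{proof}
Let $k$ be the algebraic closure of $\C(A)$. Let $I$ be the closure of the image of $\pi_0$ in the
fibre of $N_0$ over $k$. It is irreducible, and $\hat h$ maps it onto itself semilinearly. Let $S$ be
the identity component of its stabilizer in $T_0$, and let $\Lambda'\subset\Lambda$ be the character
group of $T_0/S$. Both are $\hat h$-stable.

Two points in a general fibre of $\hat h^j\colon I/S\to I/S$ differ by a translation which preserves
$I/S$. There are finitely many such translations, so the degree of this map is bounded independently
of $j$. Hence it is $1$. Being finite, $\hat h$ induces an automorphism of the normalization of
$I/S$, and of its finitely generated group of invertible functions modulo $k^*$.

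The natural map from $\Lambda'$ to this group is injective. Indeed, its kernel is a finitely
generated $\hat h$-stable group of divisors pulled back from $A$, and the union of their supports is
empty by Lemma \ref{lem:noinv}. So the eigenvalues of $\hat h$ on $\Lambda'$ are units. Therefore
$\Lambda'=0$, and $I$ is the whole fibre.
\end{proof}

\begin{thm}\label{thm:main}
The algebraic closure $F'$ of $F_0=\C(N_0)$ in $F$ is the function field of a torus bundle $N$. Every
$u\in\Sigma$ induces a finite \'etale self-map of $N$, and $F=F'\cdot uF$. That is, $\varphi_u$ is
birational between the fibres of $\pi\colon Y\dashrightarrow N$.
\end{thm}

\begin{proof}
The field $uF'$ depends only on the restriction of $u$ to $K$, so $uu'F'=u'uF'\subset uF'\cap u'F'$.
Hence the finite extensions $F_0\cdot uF'$ of $F_0$ have a smallest member $M=F_0\cdot u'F'$, and
$M=F_0\cdot\hat hM$. By comparing degrees, the normalization of $N_0$ in $M$ is isomorphic to its own
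pull-back under the \'etale map $\hat h_0$. By Lemma \ref{lem:noinv}, it has no branch divisor.

So $M$ is unramified over $N_0$. As $u'_0$ is \'etale, the same holds for the extension $M/u'F_0$,
for its subextension $u'F'/u'F_0$, and therefore for $F'/F_0$. The normalization $N$ of $N_0$ in $F'$
is thus a connected finite \'etale cover of $N_0$. The torus action lifts to it after an isogeny, so
$N$ is a torus bundle over an \'etale cover of $A$. Each $u_0$ lifts to a finite \'etale self-map of
$N$.

The fields $F'$ and $uF$ are linearly disjoint over $uF'$. Hence
\[ [F:uF]=[F:F'\cdot uF]\cdot\deg u_0 . \]
For $u=\hat h$, the first factor is $1$ by Lemma \ref{lem:lattice} and \eqref{eq:degN}. This factor is
multiplicative in $u$ and equals $1$ on $\Gal(E/K)$. As $h=fg$, it equals $1$ on all of $\Sigma$.
\end{proof}

\subsection{Applications to maps of large degree and to polynomial maps}

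In this section we describe two situations in which $\pi$ is birational, the second of which yields
Theorem \ref{thm:B}. We end with two examples.

\begin{cor}\label{cor:large}
In the situation of Theorem \ref{thm:A}, assume that the dynamical degrees of $f$ satisfy
$\lambda_n(f)>\lambda_{n-1}(f)$. Then $X$ is birational to a finite quotient of a torus bundle, on
which $f$ and $g$ lift to finite \'etale maps.
\end{cor}

\begin{proof}
If $\dim N<n$, the product formula of Dinh and Nguyen \cite{DN} shows that $\lambda_{n-1}(f)$ is at
least the degree of the map induced on $N$. This degree is $\deg f=\lambda_n(f)$. So $\dim N=n$, and
$\pi$ is birational.
\end{proof}

We say that a pair \textbf{preserves a fibration} if some subfield of $K$, of transcendence degree
over $\C$ strictly between $0$ and $n$, is stable under both maps.

\begin{thm}\label{thm:veselov}
Theorem \ref{thm:B} holds, and its proof needs neither \textup{(M)} nor \textup{(Ab)}.
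\end{thm}

\begin{proof}
The elements of $K$ fixed by $\gamma\in\Gamma\setminus\{1\}$ form a field stable under $f$ and $g$. If
it had transcendence degree $n$, some power of $\gamma$ would be the identity on $K$. As
$\deg f\geq2$, this would give a relation $g^q=f^p$ with $q\geq1$ and $p\geq0$. So there is no rank
one factor.

\medskip\noindent
$\bullet$ \textbf{The covers are rationally connected.} The field $B_m\cap K$ is stable under $f$ and
$g$, and $B_m$ is finite over it. So $\dim Z_m$ is $0$ or $n$. Suppose that it is $n$. The
normalization $Y^\circ$ of $\C^n$ in $F_m$ is affine, and $f$ lifts to an endomorphism of it. Let $Y$
be a log resolution of a projective closure of $Y^\circ$, and let $D$ be the reduced divisor at
infinity. It is big, and $K_Y$ is pseudo-effective because $Y$ is not uniruled \cite{BDPP}. So
$\operatorname{vol}(K_Y+D)>0$. But pulling back logarithmic pluricanonical forms gives
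$\operatorname{vol}(K_Y+D)\geq\deg f\cdot\operatorname{vol}(K_Y+D)$, a contradiction.

Thus $B=\C$, which is the case of Proposition \ref{prop:central} that does not use (M) or (Ab). Now
$N$ is a torus $T$. Its dimension is positive since $\deg f\geq2$, so it is $n$, as no fibration is
preserved. Hence $K=\C(T)^H$, where $H=\Gal(F/K)$.

\medskip\noindent
$\bullet$ \textbf{One has $\C^n=T/H$.} The union of the polar divisors on $T$ of the coordinates of
$\C^n$ contains its preimage under $\hat h$. It is empty by Lemma \ref{lem:noinv}, whose proof applies
to the isogenous torus $T$. So $\C[x_1,\dots,x_n]\subset\C[T]^H$.

Finitely many prime divisors of $\C^n$ are poles of elements of $\C[T]^H$. As $f$ and $g$ are finite,
their union contains its preimages under both maps. If $\{P=0\}$ were one of them, then $P\circ f^k$
and $P\circ g^k$ would be constant multiples of powers of $P$ for some $k\geq1$. This is excluded, so
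the two rings are equal.

\medskip\noindent
$\bullet$ \textbf{The group $H$ is a Weyl group.} For a lift $\varphi$ of $f$ or $g$ and for
$\sigma\in H$, there is $\sigma'\in H$ such that $\varphi\circ\sigma=\sigma'\circ\varphi$, and the
linear parts of $\sigma$ and $\sigma'$ are conjugate. So we may divide $T$ by the translations
contained in $H$, and assume that there are none. As $H$ is finite, it preserves a translate of the
maximal compact subgroup of $T$. Its lifts to the universal cover of $T$ therefore form the
complexification of a real crystallographic group $\widetilde H$.

The quotient $T/H$ is simply connected, so $\widetilde H$ is generated by the stabilizers of points
\cite{Arm}. It is smooth, so these stabilizers are generated by reflections, by the
Chevalley--Shephard--Todd theorem. Thus $\widetilde H$ is an affine Weyl group \cite[VI.2]{Bou}. For a
suitable origin, $T$ is a maximal torus of a simply connected semisimple group with Weyl group $W=H$.

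The map $\sigma\mapsto\sigma'$ is an automorphism of $W$, so some iterates of the lifts of $f$ and $g$
commute with $W$. They send the origin into $T^W$, which is the centre of the group. Their linear parts
are scalar on each simple factor, because the reflection representations of the factors are absolutely
irreducible and pairwise non-isomorphic as $W$-modules. There is only one factor, since no fibration
is preserved.
\end{proof}

\begin{ex}
The map $\pi$ of Theorem \ref{thm:A} need not be birational. The polynomial maps $(x^2,y+1)$ and
$(x^3,y+\sqrt2)$ commute and have no rank one factor. Here $N=\C^*$ and $\pi(x,y)=x$.
\end{ex}

\begin{ex}
Torus bundles cannot be replaced by semi-abelian varieties. Let $L$ be an ample symmetric line bundle
on an elliptic curve, rigidified at the origin. The isomorphisms $[d]^*L\simeq L^{d^2}$, for $d=2,3$,
define commuting \'etale self-maps of the complement $N$ of the zero section. By the product formula,
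on a quotient of dimension $r$ they have degrees $4^r$ and $9^r$, so there is no rank one factor. The
group $\pi_1(N)$ is a Heisenberg group, and the iterated preimages have a monodromy which is not
virtually abelian. On a semi-abelian variety this monodromy would be abelian.
\end{ex}

\end{document}
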